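# Positive solutions of homogeneous Schrödinger systems: synchronization for any number of components and uniqueness for the Hamiltonian system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every positive decaying solution of a cooperative, fully coupled, homogeneous Schrödinger system with equal frequencies is a constant vector times the scalar ground state. This settles the synchronization problem on $\mathbb R^N$ for any number of components. We also prove uniqueness and nondegeneracy of positive decaying solutions of $-\Delta u+u=v^p$, $-\Delta v+v=u^q$ whenever $pq>1$, and of the mixed-dispersion fourth-order Schrödinger equation in its cooperative range.

## 1. Results

Throughout, $N\ge1$ and $r=|x|$. A *positive solution* is a classical solution on $\mathbb R^N$ whose components are all positive and tend to $0$ at infinity.

### 1.1 Synchronization

Consider
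$$-\Delta u_i+u_i=\sum_{j=1}^m a_{ij}u_j^2u_i,\qquad 1\le i\le m,\quad N\le 3,\quad a_{ij}=a_{ji}\ge0. \tag{1}$$
A solution is *synchronized* if its components are proportional. The synchronization problem asks whether every positive solution has this form. The best previous results are as follows.

- For $m=2$ this is Sirakov's conjecture [17]. Wei and Yao [18] proved it for strong coupling and for $N=1$. Chen, Liu, Wei and Yang [8] completed the proof in 2026, using a Pohozaev functional specific to two cubic equations with $N=2,3$.
- For general $m$, Byeon, Heo and Wang [7] proved synchronization when $(a_{ij})$ has exactly one positive eigenvalue. They describe the case $m\ge3$ as largely open, and show that synchronization can fail on some domains when there are two or more positive eigenvalues.

We solve the problem on $\mathbb R^N$ for a much larger class of systems, which need not be variational. Let $Q$ be the positive radial solution of $-\Delta Q+Q=Q^\sigma$, $\sigma>1$. It exists exactly when $(N-2)\sigma<N+2$, and it is unique [15].

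**Theorem A.** *Let $F:[0,\infty)^m\to\mathbb R^m$ be continuous and homogeneous of degree $\sigma>1$. Assume that on $(0,\infty)^m$ it is $C^1$, that $\partial_jF_i\ge0$ for $i\ne j$, and that the matrix $DF$ is irreducible at each point. Then the positive solutions of*
$$-\Delta u_i+u_i=F_i(u),\qquad 1\le i\le m, \tag{2}$$
*are exactly the functions $c\,Q(\cdot-x_0)$ with $x_0\in\mathbb R^N$, $c\in(0,\infty)^m$ and $F(c)=c$. There are none if $(N-2)\sigma\ge N+2$.*

For irreducible $(a_{ij})$, the positive solutions of (1) therefore correspond, up to translation, to the positive solutions of $\sum_ja_{ij}c_j^2=1$. If the matrix is invertible there is at most one. A reducible symmetric matrix splits (1) into irreducible systems. Hence **every positive radial solution of (1) is synchronized, for every $m$ and every $(a_{ij})$**. The radial class is the setting of [7] on $\mathbb R^N$.

### 1.2 The Hamiltonian system

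Next consider
$$-\Delta u+au=v^p,\qquad -\Delta v+bv=u^q. \tag{3}$$
For $a=b$ this is the Hamiltonian Schrödinger system. Ground states exist when $pq>1$ and
$$\frac1{p+1}+\frac1{q+1}>1-\frac2N; \tag{4}$$
see [13, 4] and the survey [5]. For symmetry results see [13, 6, 4]. If $p=q$, then $u=v$ and Kwong's theorem gives uniqueness. For $p\neq q$ and $N\ge2$, I know of no non-perturbative uniqueness result, even for ground states. The recent theorems for the Choquard equation [12, 19] and the second-harmonic system [9] do not cover (3).

**Theorem B.** *Let $a,b,p,q>0$ with $pq>1$, and assume $a=b$ or $p=1$. Then (3) has at most one positive solution up to translation, and none unless (4) holds. The solution is radial and nondegenerate: every bounded classical solution of*
$$-\Delta\phi+a\phi=pv^{p-1}\psi,\qquad-\Delta\psi+b\psi=qu^{q-1}\phi \tag{5}$$
*is a linear combination of the pairs $(\partial_ku,\partial_kv)$.*

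**Corollary C.** *Let $q>1$, $\alpha>0$ and $\beta\ge2\sqrt\alpha$. Then $\Delta^2u-\beta\Delta u+\alpha u=u^q$ has at most one positive solution up to translation, and this solution is nondegenerate.*

To deduce this, factor the operator as $(a-\Delta)(b-\Delta)$ and set $v=(b-\Delta)^{-1}u^q$, which gives (3) with $p=1$. The earlier uniqueness results known to me for this equation concern $N=1$ or small fourth-order dispersion [1, 3].

### 1.3 Method

Theorem A carries over to positive solutions Masaki's description of ground states of homogeneous systems [16], which builds on Correia [11]. Homogeneity separates the amplitudes of a solution from its profile. Masaki extracts the scalar function $|u|$ from the vector $u$ and uses homogeneity to obtain a scalar inequality. Equality forces a common profile, and the amplitudes then solve a finite-dimensional problem. That argument requires $u$ to be a minimizer.

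We work with the logarithmic slope
$$z[f]=-f'/f,$$
which does not depend on the amplitude of $f$. In Theorem A the analogous scalar functions are $\max_iz[u_i]$ and $\min_iz[u_i]$. Euler's identity supplies the scalar inequalities, and sliding by dilations, in the spirit of [2], replaces minimality. In Theorem B, homogeneity turns the system into an order-preserving fixed-point problem for the slopes alone.

We also use integral moving planes [10] and variation diminishing [14]. In Section 4.6 we combine a rearrangement of the derivative with a dilation identity, a device used for other equations in [12, 9].

## 2. Preliminaries

Write $G_a=(a-\Delta)^{-1}$. For an open half-space $\Sigma$, let $U^\Sigma$ be the reflection of $U$ in $\partial\Sigma$, and let $G_a^\Sigma$ be the Dirichlet resolvent. Its kernel is symmetric, positive, and smaller than that of $G_a$.

If $U>0$ is radial and $-\Delta U+aU=VU$, then $z=z[U]$ satisfies
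$$z'+\frac{N-1}r z=z^2-a+V. \tag{6}$$

**Lemma 1.** *Let $U=(U_i)$ be continuous, positive and exponentially decaying. Put $E_\Sigma=\{x\in\Sigma:U_i>U_i^\Sigma\text{ for some }i\}$. Suppose there are a finite absolutely continuous measure $\mu$ and $\varepsilon>0$ such that, for every $\Sigma$:*

1. *$\mu(E_\Sigma)<\varepsilon$ implies $E_\Sigma=\emptyset$;*
2. *if $E_\Sigma=\emptyset$, then either $U^\Sigma\equiv U$, or $U_i^\Sigma>U_i$ in $\Sigma$ for all $i$.*

*Then $U$ is radial and nonincreasing about some point.*

*Proof.* Fix a direction $e$, and let $E_t$ be the set associated with $\Sigma_t=\{x\cdot e>t\}$. By condition 1, $E_t=\emptyset$ for large $t$. Let $t_0=\inf\{t:E_s=\emptyset\text{ for all }s\ge t\}$. This is finite because $U$ decays, and $E_{t_0}=\emptyset$ by continuity.

If the strict alternative held at $t_0$, dominated convergence would give $\mu(E_t)\to0$ as $t\to t_0$. By condition 1 this contradicts the definition of $t_0$. So $U$ is symmetric about $\partial\Sigma_{t_0}$ and monotone on each side. All these hyperplanes contain the barycentre of $U_1$, which proves the claim. ∎

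## 3. Proof of Theorem A

Let $u$ be a positive solution of (2), and put $V_i=F_i(u)/u_i$.

**Step 1: the components are comparable.** Homogeneity and cooperativity give
$$|F(u)|\le C|u|^\sigma,\qquad F_i(u)\ge F_i(u_ie_i)\ge-Cu_i^\sigma.$$
Comparing $\sum_i u_i$ and each $u_i$ with exponentials outside a large ball, we get for every small $\varepsilon>0$
$$c_\varepsilon e^{-(1+\varepsilon)r}\le u_i\le C_\varepsilon e^{-(1-\varepsilon)r}.$$
Hence $|V_i|\le Ce^{-2\delta r}$ for some $\delta>0$.

Let $\Gamma$ and $\Gamma_\delta$ be the fundamental solutions of $1-\Delta$ and $(1+\delta)^2-\Delta$. At infinity $\Gamma_\delta/\Gamma\asymp e^{-\delta r}$. So, outside a large ball, $\Gamma+\Gamma_\delta$ is a subsolution and $\Gamma-\Gamma_\delta$ is a supersolution for $1-\Delta-V_i$. Therefore $u_i\asymp\Gamma$ at infinity.

It follows that $u$ takes values in a convex cone $\{s:0<s_i\le Cs_j\text{ for all }i,j\}$. On this cone $|DF(s)|\le C|s|^{\sigma-1}$. Interior estimates also give $u\in H^1$.

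**Step 2: symmetry.** In a half-space $\Sigma$, the function $d=u^\Sigma-u$ solves
$$(1-\Delta)d_i=\sum_jc_{ij}d_j,\qquad c_{ij}=\int_0^1\partial_jF_i(u+td)\,dt.$$
The matrix $(c_{ij})$ is bounded, irreducible and nonnegative off the diagonal. The strong maximum principle gives condition 2 of Lemma 1.

Where some $d_i<0$, Step 1 gives $|u^\Sigma|\le C|u|$, so $|c_{ij}|\le C|u|^{\sigma-1}$. Test the equations with the negative parts $d_i^-$. The Hölder and Sobolev inequalities, with $s=N+1$, give
$$\|d^-\|_{H^1(\Sigma)}^2\le C\int_{E_\Sigma}|u|^{\sigma-1}|d^-|^2\le C\Big(\int_{E_\Sigma}|u|^{(\sigma-1)s}\Big)^{1/s}\|d^-\|^2_{H^1(\Sigma)}.$$
This yields condition 1. After a translation, $u$ is radial and nonincreasing.

**Step 3: the slopes.** Put $z_i=z[u_i]$ and $\xi_i=z_i/r$. In $\{x_1>0\}$, the function $-\partial_1u_i$ is a nonnegative, nonzero strong supersolution for $1-\Delta-\partial_iF_i(u)$. By the strong maximum principle and Hopf's lemma, $u_i'<0$ for $r>0$ and $u_i''(0)<0$. So $\xi_i$ is continuous and positive on $[0,\infty)$.

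Also $z_i\to1$ at infinity, by (6) and $V_i\to0$. Indeed, if $z_i\ge1+\varepsilon$ at a large radius, then $z_i$ blows up at a finite radius. If $z_i\le1-\varepsilon$ at a large radius, then $z_i$ later becomes negative. Thus $z_i\asymp\min(r,1)$.

Differentiating $V_i$ and using Euler's identity $\sum_lu_l\partial_lF_i=\sigma F_i$ gives the key formula
$$\frac{V_i'}r=-(\sigma-1)\xi_iV_i+\sum_{l\ne i}\frac{u_l\,\partial_lF_i(u)}{u_i}\,(\xi_i-\xi_l). \tag{7}$$
The right side is continuous on $[0,\infty)$. The sum is nonnegative where $\xi_i$ is the largest of the $\xi_l$, and nonpositive where it is the smallest.

**Step 4: sliding.** Define
$$R(\lambda,r)=\frac{\lambda\min_jz_j(\lambda r)}{\max_iz_i(r)}=\frac{\lambda^2\min_j\xi_j(\lambda r)}{\max_i\xi_i(r)}.$$
By Step 3, $R$ is continuous on $[1,\infty)\times[0,\infty]$, with $R(\lambda,\infty)=\lambda$ and $R\ge c\lambda$ for some $c>0$.

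Suppose the $z_i$ are not all equal. Then $\min_rR(1,r)<1$, so there is $\lambda>1$ with $\min_rR(\lambda,r)=1$. This minimum is attained at a finite $r_0\ge0$. Choose $i$ maximizing $\xi_i(r_0)$ and $j$ minimizing $\xi_j(\lambda r_0)$. Set
$$\tilde u(r)=u_j(\lambda r),\qquad\tilde V(r)=\lambda^2V_j(\lambda r),\qquad D=z[\tilde u]-z_i.$$
Then $D\ge0$ everywhere and $D(r_0)=D'(r_0)=0$. This includes the case $r_0=0$, where $D'(0)=\lambda^2\xi_j(0)-\xi_i(0)$. Subtracting two copies of (6) gives
$$D'+\Big(\frac{N-1}r-z[\tilde u]-z_i\Big)D=B,\qquad B:=\tilde V-V_i-(\lambda^2-1).$$
Hence $B(r_0)=0$.

Apply (7) to $i$ at $r_0$ and to $j$ at $\lambda r_0$. Since $\lambda^2\xi_j(\lambda r_0)=\xi_i(r_0)$,
$$\lim_{r\downarrow r_0}\frac{B'(r)}r\le-(\sigma-1)\xi_i(r_0)\,(\tilde V-V_i)(r_0)=-(\sigma-1)\xi_i(r_0)(\lambda^2-1)<0.$$
So $B<0$ immediately to the right of $r_0$. There
$$(r^{N-1}u_i\tilde uD)'=r^{N-1}u_i\tilde uB<0,$$
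which forces $D<0$, a contradiction.

Thus $u=cU$ for a positive vector $c$ and a scalar function $U$, and $-\Delta U+U=(F_i(c)/c_i)U^\sigma$ for each $i$. The coefficient is therefore independent of $i$. It is positive, as one sees at the maximum of $U$. Rescaling $c$ makes it $1$, and then $U=Q$. The converse is immediate. ∎

## 4. Proof of Theorem B

### 4.1 Normalization, decay and symmetry

A positive solution satisfies $u=G_av^p$ and $v=G_bu^q$. Put
$$w=G_au^q,\qquad y=(b-\Delta)u.$$
If $a=b$, then $w=v$ and $y=v^p$. If $p=1$, then $y=w$. In both cases
$$w=v-(a-b)u,\qquad vy=v^pw,\qquad\nabla y=pv^{p-1}\nabla w. \tag{8}$$
When $a=b$ we may exchange $u$ and $v$. When $p=1$, replacing $v$ by $w$ exchanges $a$ and $b$. So we may assume
$$p\le q,\qquad q>1,\qquad a\ge b.$$
In particular $0<w\le v$.

**Decay.** Jensen's inequality gives $u^q\le a^{1-q}G_av^{pq}$. Hence $v\le k*v^{pq}$, where $k$ is the kernel of $a^{1-q}G_bG_a$. Choose $\delta>0$ with $A=\int ke^{\delta|x|}<\infty$. Since $v\to0$ and $pq>1$, we have $v^{pq}\le v/(2A)+Ce^{-\delta r}$. Iteration gives
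$$v\le2^{-n}\|v\|_\infty+2ACe^{-\delta r}\quad\text{for all }n.$$
So $v$, and then $u$, decays exponentially.

**Symmetry.** Condition 2 of Lemma 1 follows from
$$u^\Sigma-u=G_a^\Sigma\big((v^\Sigma)^p-v^p\big),\qquad v^\Sigma-v=G_b^\Sigma\big((u^\Sigma)^q-u^q\big).$$
For condition 1, put $f=(1-u^\Sigma/u)_+\mathbf 1_\Sigma$ and $g=(1-v^\Sigma/v)_+\mathbf 1_\Sigma$. Since $1-t^p\le\max(1,p)(1-t)$ on $[0,1]$, and likewise for $q$,
$$f\le C\,\frac{G_a(v^pg)}{G_av^p},\qquad vg\le C\,G_b(u^qf).$$
Let $d\mu=u^{q+1}dx$. As $p>1/q$, we can choose $s\in(1+1/q,\,p+1)$ so close to $p+1$ that $G_b:L^s\to L^{p+1}$ is bounded. Jensen's inequality and $w\le v$ give
$$\int f^{p+1}d\mu\le C\int u^qG_a(v^pg^{p+1})=C\int wv^pg^{p+1}\le C\|vg\|_{p+1}^{p+1}\le C\|u^qf\|_s^{p+1}.$$
Since $u^{qs}\le Cu^{q+1}$, it follows that
$$\|f\|_{L^{p+1}(\mu)}\le C\|f\|_{L^s(\mu)}\le C\mu(E_\Sigma)^{\frac1s-\frac1{p+1}}\|f\|_{L^{p+1}(\mu)}.$$
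If $\mu(E_\Sigma)$ is small, then $f=0$, and hence $g=0$. So Lemma 1 applies.

From now on all solutions are centred at $0$. Put $z_1=z[u]$ and $z_2=z[v]$. As in Step 3 of Section 3, $z_i/r$ is continuous and positive on $[0,\infty)$. Each $z_i$ is bounded, since otherwise (6), with $V>0$, would force blow-up at a finite radius. Thus $u,v,w,y$ and their gradients decay exponentially.

### 4.2 A solution flatter than two given solutions

For positive radial functions, write $f\preceq g$ if $g/f$ is nonincreasing, that is, if $z[f]\le z[g]$.

Let $\mathcal L$ be the class of positive, radial, nonincreasing $C^1$ functions $f$ for which $\log f$ is a convex function of $r^2$. The last condition says that $z[f]/r$ is nonincreasing.

**Lemma 2.**

1. *Let $\rho>0$ and $\rho f$ be bounded, radial and locally Lipschitz. If $f$ is monotone, then $G_a(\rho f)/G_a\rho$ is monotone in the same direction.*
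2. *$G_a$ maps $\mathcal L$ into $\mathcal L$.*

*Proof.* Suppose a bounded radial $C^2$ function $D$ takes alternating strict signs at increasing radii. Then $(a-\Delta)D$ takes the same signs, in the same order, at some increasing radii. This follows from the maximum principle for bounded functions, applied on each nodal ball, annulus or exterior region of $D$.

For part 1, apply this to $D=G_a(\rho(f-t))$ for each constant $t$.

For part 2, let $f\in\mathcal L$ and $U=G_af$. By part 1 with $\rho=1$, $U$ is nonincreasing. Suppose $\log U$ is not convex in $r^2$. Raising a suitable chord slightly, we find $\gamma=te^{-cr^2/2}$, with $t>0$ and $c\ge0$, such that $U-\gamma$ takes the signs $-,+,-$. Then so does
$$\frac{(a-\Delta)(U-\gamma)}\gamma=\frac f\gamma-(a+Nc-c^2r^2).$$
This is impossible, because the right side is convex in $r^2$. ∎

Consequently the map $Sf=G_a\big((G_bf^q)^p\big)$ preserves both $\preceq$ and $\mathcal L$. It is homogeneous of degree $pq$, and $Su=u$ for every positive solution.

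**Lemma 3.** *Let $u^{(1)},u^{(2)}$ be the first components of two positive solutions. There is a positive solution $(u,v)$ with $u,v\in\mathcal L$ and $u\preceq u^{(i)}$ for $i=1,2$.*

*Proof.* Define $f_0\in\mathcal L$ by $f_0(0)=1$ and
$$\frac{z[f_0](r)}r=\min_{i=1,2}\ \min_{0\le s\le r}\frac{z[u^{(i)}](s)}s>0.$$
Then $f_0\preceq u^{(i)}$ for both $i$. Any $f\in\mathcal L$ with $f\preceq u^{(i)}$ for both $i$ satisfies $f\preceq f_0$. In particular $Sf_0\preceq f_0$.

Put $g_n=G_bf_n^q$, $c_n=Sf_n(0)$ and $f_{n+1}=Sf_n/c_n$. By induction $f_n\in\mathcal L$ and $f_{n+1}\preceq f_n$. So $f_n\le f_{n+1}\le1$, and the $f_n$ are uniformly Lipschitz. Hence $f_n\to f$ and $g_n\to g=G_bf^q$ locally uniformly, $c_n\to c>0$, and $Sf=cf$. Thus $f$ is smooth, $f\in\mathcal L$, and $f\preceq u^{(i)}$.

Set $u=c^{-1/(pq-1)}f$ and $v=G_bu^q$. This pair solves (3). It remains to show that $f(\infty)=0$.

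Let $B$ be a ball in $\{x_1>0\}$, with first Dirichlet eigenvalue $\nu$ and eigenfunction $\varphi>0$. The functions $\eta_n=-\partial_1f_n$ and $\zeta_n=-\partial_1g_n$ are nonnegative on $B$ and satisfy
$$(b-\Delta)\zeta_n=qf_n^{q-1}\eta_n,\qquad c_n(a-\Delta)\eta_{n+1}=pg_n^{p-1}\zeta_n.$$
For $\zeta\ge0$, Green's formula gives $\int_B\varphi(-\Delta\zeta)\le\nu\int_B\varphi\zeta$. Therefore
$$c_n(a+\nu)(b+\nu)\int_B\varphi\eta_{n+1}\ge pq\,\inf_Bg_n^{p-1}\,\inf_Bf_n^{q-1}\int_B\varphi\eta_n.$$
Since $\eta_0>0$, all these integrals are positive. Also $\eta_{n+1}\le(f_{n+1}/f_n)\eta_n$, because $f_{n+1}\preceq f_n$. Dividing by $\int_B\varphi\eta_n$ and letting $n\to\infty$ gives
$$c(a+\nu)(b+\nu)\ge pq\,\inf_Bg^{p-1}\,\inf_Bf^{q-1}.$$

Suppose $\ell=f(\infty)>0$, and put $\ell'=g(\infty)$. Then $b\ell'=\ell^q$ and $ac\ell=(\ell')^p$. First send $B$ to infinity, and then let its radius tend to infinity. We obtain
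$$abc\ge pq\,(\ell')^{p-1}\ell^{q-1}=pq\,abc,$$
contradicting $pq>1$. ∎

### 4.3 Two monotone ratios

We use the following observation twice.

**(W)** *Suppose $W(0)=W(\infty)=0$ and $W'=\omega\Phi$ on $(0,\infty)$, with $\omega>0$. If $\Phi$ is nonincreasing on every interval where $W<0$, then $W\ge0$.*

Indeed, on a maximal interval where $W<0$, the derivative $W'$ would be negative at one point and positive at a later point.

**Lemma 4.** *Every positive solution satisfies $u\preceq v$ and $u\preceq w$. More precisely, $W_0=r^{N-1}(u'v-uv')$ satisfies*
$$W_0\ge0,\qquad W_0'=r^{N-1}(u^{q+1}-v^pw). \tag{9}$$

*Proof.* The formula for $W_0'$ follows from (3) and (8). It can be written as $W_0'=r^{N-1}v^{p+1}\Phi$, where
$$\Phi=u^{q-p}(u/v)^{p+1}+(a-b)\,u/v-1.$$
Where $W_0<0$, the ratio $u/v$ decreases. So does $\Phi$, because $q\ge p$ and $a\ge b$. By (W), $W_0\ge0$. Thus $v/u$ and $w/u=v/u-(a-b)$ are nonincreasing. ∎

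**Lemma 5.** *If a positive solution has $u,v\in\mathcal L$, then $Y=-\Delta u/u$ is bounded, nonincreasing and nonconstant.*

*Proof.* Put $V_1=v^p/u=Y+a$ and $V_2=u^q/v$. The function $Y$ is nonconstant because $-\Delta$ has no $L^2$ eigenfunction. It remains to prove that the positive function $V_1$ is nonincreasing. For $p\ge1$ this follows from Lemma 4.

Let $p<1$, so that $a=b$. The energy
$$E=u'v'-auv+\frac{v^{p+1}}{p+1}+\frac{u^{q+1}}{q+1}$$
vanishes at infinity and satisfies
$$E'=-\frac{2(N-1)}ru'v'=H\,(uv)',\qquad H=\frac{2(N-1)}{r/z_1+r/z_2}.$$
Since $u,v\in\mathcal L$, the function $H$ is nonincreasing. Integrating from $r$ to infinity gives $e:=E/(uv)\le H$. Hence
$$e'=(z_1+z_2)(e-H)\le0.$$

Now let $W=r^{N-1}(u'v-puv')=r^{N-1}uv\,(pz_2-z_1)$. Then $W'=r^{N-1}uv\,\Phi$, where
$$\begin{aligned}\Phi&=(1-p)(a+z_1z_2)+pV_2-V_1\\&=(1-p)(2a+e)+\frac{pq+2p-1}{q+1}V_2-\frac2{p+1}V_1.\end{aligned}$$
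Where $W<0$ we have
$$V_1'/V_1=z_1-pz_2>0,\qquad V_2'/V_2=z_2-qz_1<(1-pq)z_2<0.$$
So $\Phi$ decreases there. By (W), $pz_2\ge z_1$, which says that $V_1'\le0$. ∎

### 4.4 A dilation identity

Let $f$ be continuous with $uf$ bounded. Define
$$g=\frac{G_b(u^qf)}v,\qquad h=Kf:=\frac{G_a(v^pg)}u.$$
Note that $f=1$ gives $g=h=1$. By Jensen's inequality,
$$|vg|\le CG_b(u^{q-1})\le Cv^{1-1/q},\qquad\text{so}\qquad|v^pg|\le Cv^{p-1/q}. \tag{10}$$
Thus $v^pg$, $uh$ and $\nabla(uh)$ decay exponentially.

The resolvents are symmetric, $u=G_by$ and $w=G_au^q$. With (8), this gives
$$\int fu^{q+1}=\int g\,vy=\int g\,v^pw=\int hu^{q+1}. \tag{11}$$

Put $\Lambda=x\cdot\nabla$. From $\Delta\Lambda=\Lambda\Delta+2\Delta$ and (8),
$$\begin{aligned}(b-\Delta)\Lambda u&=pv^{p-1}\Lambda w+2y-2bu,\\ (a-\Delta)\Lambda w&=qu^{q-1}\Lambda u+2u^q-2aw.\end{aligned}$$
Multiply the first equation by $vg$ and the second by $p\,uh$. Integrate, add, and use (11). The terms in $\Lambda w$ cancel, leaving
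$$\int(f-pq\,h)\,u^q\Lambda u=2(p+1)\int fu^{q+1}-2pa\int h\,uw-2b\int g\,uv. \tag{12}$$

For $f=1$ this is the Pohozaev identity
$$pa\int uw+b\int uv=\kappa\int u^{q+1},\qquad\kappa=p+1-\frac{N(pq-1)}{2(q+1)}. \tag{13}$$
In particular $\kappa>0$, which is equivalent to (4).

### 4.5 Uniqueness

We use Chebyshev's integral inequality. For a probability measure of full support on $(0,\infty)$, two continuous functions that are monotone in the same direction have nonnegative covariance. The covariance is positive unless one of them is constant.

For a positive solution and $\chi\in\{v,w\}$, put
$$I_\chi=\frac{\int Yu\chi}{\int u\chi},\qquad Y=-\frac{\Delta u}u.$$
We have $(Y+a)u=v^p$ and $(Y+b)u=y$. So (11) with $f=1$ gives
$$\int u^{q+1}=(a+I_w)\int uw=(b+I_v)\int uv.$$
Thus (13) becomes
$$\frac{pa}{a+I_w}+\frac b{b+I_v}=\kappa, \tag{14}$$
with positive denominators. The constant $\kappa$ does not depend on the solution.

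Take two positive solutions, and let $(u,v)$ be the solution given by Lemma 3. Let $(\tilde u,\tilde v)$ be either of the original two, and mark its associated quantities with a tilde. Then $u\preceq\tilde u$. For $\chi\in\{v,w\}$, Lemma 2 gives $\chi\preceq\tilde\chi$, and Lemma 4 gives $\tilde u\preceq\tilde\chi$. Integration by parts yields
$$\int(\tilde Y-Y)\,\tilde u\tilde\chi=\int\big(z[\tilde u]-z[u]\big)\big(z[\tilde\chi]-z[u]\big)\,\tilde u\tilde\chi\ge0.$$

The ratio $\theta=\tilde u\tilde\chi/(u\chi)$ is nonincreasing. By Lemma 5, $Y$ is nonincreasing and nonconstant. Chebyshev's inequality with weight $u\chi$ therefore gives
$$\tilde I_\chi\ge\frac{\int Y\theta\,u\chi}{\int\theta\,u\chi}\ge I_\chi,$$
and the last inequality is strict unless $\theta$ is constant.

Both solutions satisfy (14), so $\theta$ must be constant. Its two factors $\tilde u/u$ and $\tilde\chi/\chi$ are nonincreasing, so $\tilde u=tu$ for a constant $t>0$. Applying $S$ gives $t^{pq}=t$, and hence $t=1$.

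Both original solutions therefore equal $(u,v)$. This proves uniqueness, and shows that Lemma 5 applies to the unique solution.

### 4.6 Nondegeneracy

Let $(\phi,\psi)$ be a bounded solution of (5). Then $\psi=qG_b(u^{q-1}\phi)$. By (10), $v^{p-1}\psi$ decays exponentially. Hence $\phi=pG_a(v^{p-1}\psi)$, and $\phi$ and $\nabla\phi$ decay exponentially.

Since $u''(0)\ne0$, we may subtract translation modes to arrange $\nabla\phi(0)=0$. We show that $\phi=0$, which also gives $\psi=0$.

**The function $\phi$ is radial.** Let $\Sigma=\{x\cdot n>0\}$ for a unit vector $n$, and put $\phi_o=\phi-\phi^\Sigma$. On $\Sigma$ we have $\phi_o=T\phi_o$, where
$$T\eta=G_a^\Sigma\big(pv^{p-1}G_b^\Sigma(qu^{q-1}\eta)\big)$$
has a positive kernel. Put $P=-\partial_nu$, which is positive on $\Sigma$. By (8),
$$G_a^\Sigma(qu^{q-1}P)=-\partial_nw,\qquad G_b^\Sigma(-pv^{p-1}\partial_nw)=P.$$
It follows that $\int_\Sigma u^{q-1}P\,T|\phi_o|=\int_\Sigma u^{q-1}P\,|\phi_o|$. So equality holds in $|T\phi_o|\le T|\phi_o|$, and $\phi_o$ has one sign in $\Sigma$, say $\phi_o\ge0$.

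Then $(a-\Delta)\phi_o\ge0$ in $\Sigma$. Since $\nabla\phi_o(0)=0$, Hopf's lemma gives $\phi_o=0$. As $n$ is arbitrary, $\phi$ is radial.

**The radial case.** The function $f_*=\phi/u$ satisfies $f_*=pq\,Kf_*$. If it is constant, it is zero, because $K1=1$ and $pq>1$. Suppose it is nonconstant. Define a radial function $f$ by
$$f'=|f_*'|,\qquad\int fu^{q+1}=0.$$
The product $uf$ is bounded, because $u$ is nonincreasing and so
$$u(r)\int_0^r|f_*'|\,ds\le\int_0^\infty(|\phi'|+z_1|\phi|)\,ds<\infty.$$

Let $g$ and $h=Kf$ be as in Section 4.4. By Lemma 2 they are nondecreasing. The function $g$ is nonconstant, because $G_b$ is injective. The functions $f\pm f_*$ are nondecreasing, and hence so are $pq\,K(f\pm f_*)=pq\,h\pm f_*$. Therefore
$$pq\,h'\ge f'. \tag{15}$$

All the integrals in (11) vanish. Integrating by parts on the left of (12) gives
$$\int r\,(f'-pq\,h')\,u^{q+1}=2(q+1)\Big(pa\int h\,uw+b\int g\,uv\Big). \tag{16}$$
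We claim that the right side is positive.

First, $\int g\,(Y+b)uv=\int g\,vy=0$. The function $Y+b$ is positive, nonincreasing and nonconstant, while $g$ is nondecreasing and nonconstant. Chebyshev's inequality gives $\int g\,uv>0$.

Second, by (9) and $\int hu^{q+1}=0$,
$$\int h\,(Y+a)uw=\int h\,v^pw=|\mathbb S^{N-1}|\int_0^\infty h'W_0\,dr\ge0.$$
There is no boundary term, since $W_0(0)=0$ and $hW_0=O(r^{N-1}v)$. Chebyshev's inequality now gives $\int h\,uw\ge0$.

So the right side of (16) is positive, contradicting (15). Hence $\phi=0$, and Theorem B is proved. ∎
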